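\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E_{\mathcal A}}
\newcommand{\sE}{\mathsf E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\br}{\boldsymbol\rho}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\begin{document}
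\title[Random sound waves in compressible Euler flow]{Random sound waves in 3D compressible Euler flow: well-posedness down to the Lipschitz threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The 3D compressible Euler equations are known to be ill-posed in $H^2$. We prove that they almost surely have a unique local classical solution when the acoustic part of the data is a Gaussian field of any Sobolev regularity $s>1$ and the vorticity is an arbitrary $C^{1,\beta}$ field. This exponent is one derivative below the deterministic threshold and half a derivative below scaling, and it is optimal for classical solutions. The proof also gives deterministic well-posedness in Banach spaces whose Sobolev regularity is arbitrarily close to $\frac32$. Strichartz estimates are replaced by a pointwise bilinear estimate on characteristic hypersurfaces.
\end{abstract}
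\maketitle

\section{Introduction and Results}
\subsection{Overview}
We study the isentropic Euler system on the torus $\T^3=(\R/2\pi\mathbb Z)^3$,
\begin{equation}\label{CEE}
\begin{cases}
\rho_t+\dv(\rho v)=0,\\
v_t+(v\cdot\nabla)v+\rho^{-1}\nabla p=0,
\end{cases}
\qquad p=\rho^\gamma,\quad\gamma>0,
\end{equation}
with data $(\rho_0,v_0)$ away from vacuum. Zhang and Andersson \cite{ZA} ask how much Sobolev regularity the data must have. If all data in $H^s$ are admitted, one needs $s>2$ even when the vorticity is smooth. The obstruction comes from very special sound waves, concentrated both in position and in direction. We ask the same question for \emph{typical} sound waves, and show that the threshold for classical solutions is then $s=1$.

\subsection{Background}
Energy estimates give local well-posedness for $s>\frac52$, see Majda \cite{M}. Irrotational flows obey a quasilinear wave equation. For such equations the exponent was lowered by Bahouri--Chemin \cite{BC}, Tataru \cite{T} and Klainerman--Rodnianski \cite{KR}, and finally to $s>2$ by Smith--Tataru \cite{ST}. Lindblad \cite{L} showed that this is sharp, and An--Chen--Yin \cite{ACY} proved ill-posedness at $s=2$ for the Euler equations themselves.

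With vorticity $\omega=\curl v$, the wave-transport structure of Luk--Speck \cite{LS} led to several results at the same acoustic regularity. Disconzi--Luo--Mazzone--Speck \cite{DLMS} treated $\rho_0,v_0,\omega_0\in H^{2+}$ with $\curl\omega_0$ H\"older continuous. Wang \cite{W} needed no H\"older condition, and \cite{ZA} gave a second proof of her theorem. Andersson--Zhang \cite{AZ} then reached $\omega_0\in H^2$.

For semilinear dispersive equations, random data are known to behave much better than the worst data, since the work of Bourgain \cite{B} and Burq--Tzvetkov \cite{BT}; see Deng--Nahmod--Yue \cite{DNY} for later developments. The result closest to ours is due to Bringmann \cite{Br}. For $\Box u=|\nabla u|^2$ in three dimensions, where the deterministic threshold is also $2$, he proved almost sure local existence for Wiener randomized data in $H^s$, $s\ge1.984$.

\subsection{Motivation and contribution}
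A Gaussian field of regularity $s>1$ belongs to $C^{1,\alpha}$, which would be ample in one space dimension. In three dimensions sound waves can focus, and even the linear wave group loses a full derivative in H\"older spaces. One must therefore show that the nonlinear evolution does not create focusing waves. Our argument has three new parts:

(i) a concentration argument which reduces the problem to a deterministic estimate for an average of solutions;

(ii) a pointwise bilinear estimate on characteristic hypersurfaces, which gains one derivative and so exactly compensates for focusing;

(iii) a propagation estimate for wave packet coefficients in the supremum norm, for acoustic metrics that are only $C^{1,\alpha}$.

Several ideas are borrowed. Freezing the low frequencies of the data and treating them as part of the linear operator comes from \cite{Br,DNY}. The regularity of characteristic hypersurfaces rests on the cancellation in the Raychaudhuri equation used in \cite{KR,ST}. The H\"older estimate for the vorticity follows \cite{LS,DLMS}. The space $\cX^\beta$ below is a Besov version of the dual of Smith's Hardy space for Fourier integral operators \cite{Sm}. Hassell--Rozendaal \cite{HR} used such spaces for linear wave equations with $C^{1,1}$ coefficients.

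\subsection{Quantities and notations}
We write $\partial$ for the spatial gradient, $\mathbf T=\partial_t+v\cdot\partial$, and $\tau_zf=f(\cdot-z)$.

\begin{definition}
Fix $\bar\rho>0$. Let $\br=\ln(\rho/\bar\rho)$, let $c=\sqrt{p'(\rho)}$ be the speed of sound, and let $\bar c$ be its value at $\bar\rho$. Set
\[
q=\int_0^{\br}c\,d\br,\qquad\text{so that}\qquad c=\bar c+\tfrac{\gamma-1}2\,q .
\]
\end{definition}
For $U=(q,v)$ put $\sE U=(\dv v,\partial q)$ and $Q(U,U')=v\cdot\partial U'+\frac{\gamma-1}2q\,\sE U'$. As long as $c>0$, \eqref{CEE} is equivalent to the symmetric system
\begin{equation}\label{sym}
\partial_tU+\bar c\,\sE U+Q(U,U)=0,\qquad U(0)=U_0 .
\end{equation}
Let $\Pi$ be the orthogonal projection onto $\{(q,v):\curl v=0\}$, and $\Pi^\perp=1-\Pi$. Then $\Pi$ commutes with $\sE$, we have $\sE^2\Pi=\Delta\Pi$, and $\Pi^\perp U=(0,-\Delta^{-1}\curl\omega)$.

Fix a smooth $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Let $P_{\le K}=\chi(|D|/K)$, $P_1=P_{\le1}$, and $P_K=P_{\le K}-P_{\le K/2}$ for dyadic $K\ge2$. For a unit vector $e$ let
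\[
S_{e,\mu}=\chi(|D\times e|/\mu).
\]
This operator averages over discs of radius $\mu^{-1}$ orthogonal to $e$.

\begin{definition}
For $0<\beta<1$ set $\|U\|_{\cX^\beta}=\sup_K\sup_e K^{2+\beta}\|S_{e,K^{1/2}}P_KU\|_{L^\infty}$.
\end{definition}

\begin{definition}
Let $(u_j)$ be a real orthonormal basis of $\Pi L^2$ with $-\Delta u_j=\lambda_j^2u_j$, and let $(g_j)$ be independent standard Gaussians. A \emph{random sound field of regularity $s$} is a series
\begin{equation}\label{zeta}
\zeta=\sum_ja_jg_ju_j,\qquad |a_j|\le C\langle\lambda_j\rangle^{-s-\frac32}.
\end{equation}
\end{definition}
Almost surely $\zeta\in H^r$ for all $r<s$. If $|a_j|\simeq\langle\lambda_j\rangle^{-s-3/2}$, then almost surely $\zeta\notin H^s$.

\subsection{Statement of results}
\begin{theorem}\label{main}
Let $s>1$, $0<\beta<1$ and $0<\alpha<\min(s-1,\beta)$. Let $U_*=(q_*,v_*)$ satisfy
\begin{equation}\label{det}
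U_*\in\cX^\beta,\qquad\curl v_*\in C^{1,\beta},
\end{equation}
and let $\zeta$ be a random sound field of regularity $s$. For almost every sample of $U_0=U_*+\zeta$ with $\min c|_{t=0}>0$, there is $T_*>0$ such that \eqref{sym} has a unique solution $U\in C^1([0,T_*]\times\T^3)$, and $c>0$. Moreover,

$(1)$ $U$ and $\omega$ belong to $L^\infty([0,T_*],C^{1,\alpha})$;

$(2)$ $U\in L^\infty([0,T_*],H^r)$ whenever $U_0\in H^r$, $r\ge0$;

$(3)$ for all large dyadic $\ell$ the smooth solutions with data $P_{\le\ell}U_0$ exist on $[0,T_*]$, and they converge to $U$ in $C^1$.
\end{theorem}

\begin{theorem}\label{main2}
Let $0<\alpha<\beta<1$, and let $U_0=U_*$ satisfy \eqref{det} and $c\ge c_0>0$. Then the conclusions of Theorem \ref{main} hold, and $U\in L^\infty([0,T_*],\cX^\alpha)$. The time $T_*$ and the bounds depend on the data only through $c_0$ and the norms in \eqref{det}. On such bounded sets of data the solution map is Lipschitz in $L^2$.
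\end{theorem}

\begin{remark}
The condition $s>1$ is optimal for classical solutions. If $s\le1$ and $|a_j|\simeq\langle\lambda_j\rangle^{-s-3/2}$, then almost surely $U_0\notin H^1$. There is then not even a continuous solution with $\partial U\in L^1_tL^\infty_x$. Indeed, such a solution lies in $H^1$ at some time, and the $L^2$ estimate for $U-\tau_zU$, run backwards, would give $U_0\in H^1$.
\end{remark}

\begin{remark}
We have $C^{2,\beta}\subset\cX^\beta\subset C^{1,\beta}$. By Lemma \ref{cap}, $\cX^\beta$ contains almost every random sound field of regularity $s>\frac32+\beta$. So it is not contained in $H^r$ for any $r>\frac32+\beta$. The exponent $\frac32$ is critical for the scaling of \eqref{CEE}.
\end{remark}

\begin{remark}
The initial vorticity is deterministic. It satisfies the H\"older condition of \cite{DLMS}, but need not lie in $H^2$. We make no claim about rougher vorticity.
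\end{remark}

\subsection{A sketch of the proof}
We propagate the bound
\begin{equation}\label{heur}
\|S_{e,K\theta}P_KU\|_{L^\infty}\lesssim\theta\,K^{-1-\alpha},\qquad\theta\ge K^{-1/2}.
\end{equation}
It says that the waves travelling within an angle $\theta$ of a given direction add up with square root cancellation.

To recover \eqref{heur} at a frequency $N$, we freeze the data below a frequency $M$ slightly smaller than $N$. By $L^2$ stability, the solution is a Lipschitz function of the remaining Gaussians, with constant $M^{-s-3/2}$. Gaussian concentration then gives \eqref{heur} for $U-\bar U$, where $\bar U$ is the average over these variables.

The average has the source $\partial\,\mathbb E(U-\bar U)^2$, of size $N^{-1-2\alpha}$. No randomness is left in it, so the wave it generates may focus and grow by a factor $N$. We have to gain this factor back. On a flat characteristic plane with generator $L=\partial_t+\partial_3$, a free wave $w$ satisfies $L\nu=\Delta_yw$, where $\nu=(\partial_t-\partial_3)w$ and $y=(x_1,x_2)$. Hence
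\begin{equation}\label{model}
2\partial_3(w_1w_2)=L\big(w_1w_2-\nu_1\Delta_y^{-1}\nu_2\big)+\dv_y(\cdots).
\end{equation}
Waves of frequency $N$ at an angle $\theta$ to $L$ thus contribute with a gain $(N\theta^2)^{-1}$, while \eqref{heur} gives $\theta^2$. The product of these two factors is $N^{-1}$.

We use \eqref{model} on the characteristic hypersurfaces of $P_{\le M}\bar U$, which turn out to be $C^{2,\alpha}$. The errors in the equation $L\nu=\Delta_yw$ are too large to be estimated pointwise. They are themselves products of waves, however, and a finite iteration of the same estimate controls them.

\subsection{Outline of the paper}
Section 2 collects basic estimates. Sections 3 and 4 reduce both theorems to an estimate for the averaged flow. Section 5 treats the characteristic hypersurfaces and Section 6 the bilinear estimates. Section 7 completes the proof.

\section{Preliminaries: commutator, stability and concentration estimates}
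Fix $\alpha,\beta,s$ as in Theorem \ref{main}. For Theorem \ref{main2} take $\zeta=0$ and $s=2$. Put
\[
[U]_K=\sup_e\sup_{\mu\ge K^{1/2}}K^{2+\alpha}\mu^{-1}\|S_{e,\mu}P_KU\|_{L^\infty},\qquad\|U\|_{\cZ}=\sup_K\,[U]_K .
\]
Taking $\mu=2K$ shows that $\cZ\subset C^{1,\alpha}$. We use the Littlewood--Paley description of H\"older spaces freely, see \cite{BCD}.

\begin{lemma}\label{cap}
For $\mu\ge K^{1/2}$ we have
\begin{align}
\|S_{e,\mu}P_{\le K}U\|_{L^\infty}&\lesssim\mu K^{1/2}\|U\|_{L^2},\label{cap1}\\
\|S_{e,\mu}P_KU\|_{L^\infty}&\lesssim\min(\mu^2/K,K)\,\sup_{e'}\|S_{e',K^{1/2}}P_KU\|_{L^\infty}.\label{cap2}
\end{align}
In particular $\cX^\alpha\subset\cZ$. For each $s'<s$, almost surely $\|S_{e,\mu}P_K\zeta\|_{L^\infty}\le C\mu K^{-s'-1}$ for all $K,e,\mu$, with a random constant $C$. Hence $\zeta\in\cZ$.
\end{lemma}
\begin{proof}
The symbol in \eqref{cap1} is supported on $O(\mu^2K)$ lattice points. For \eqref{cap2}, cut the annulus into sectors whose aperture is a small multiple of $K^{-1/2}$. The cutoffs have kernels bounded in $L^1$, as in \cite{SSS}. On a sector with axis $e'$ the operator $S_{e',K^{1/2}}$ is the identity, and $O(\min(\mu^2/K,K))$ sectors meet the support of the symbol of $S_{e,\mu}$.

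By \eqref{cap1}, $S_{e,\mu}P_K\zeta(x)$ is Gaussian with standard deviation $O(\mu K^{-s-1})$. The last claim follows from a union bound over a net of $K^{O(1)}$ values of $(e,\mu,x)$ and the Borel--Cantelli lemma.
\end{proof}

An \emph{average at scale $K^{-1}$} is an integral over translation parameters $z$ against a measure whose moments $\int\langle Kz\rangle^k$, $k\ge0$, are all bounded. The measure may be signed or matrix valued. Products of vectors always stand for products of their components.

\begin{lemma}\label{comm}
Let $P$ be one of $P_{\le K}$, $P_K\Pi$, $K^{-1}\partial P_K\Pi$. Then $Q(V,PU)-PQ(V,U)$ is an average at scale $K^{-1}$ of products $\tau_{z_1}\partial V\,\tau_{z_2}U$. It is also bounded pointwise by $CK^{-1-\alpha}\|V\|_{C^{1,\alpha}}\|U\|_{C^{1,\alpha}}$.
\end{lemma}
\begin{proof}
Since $P$ commutes with $\partial$ and $\sE$, we have a sum of terms
\[
\int k(z)\big(V(x)-V(x-z)\big)\partial U(x-z)\,dz,\qquad\int zk(z)\,dz=0,
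\]
where $k$ is a Schwartz kernel at scale $K^{-1}$. For the first claim, integrate by parts and write the difference of $V$ as an integral of $\partial V$. For the second, replace $\partial U(x-z)$ by $\partial U(x)$ and the difference by $z\cdot\partial V(x)$.
\end{proof}

\begin{lemma}\label{stab}
Let $U,U'$ be smooth solutions on $[0,T]$, $T\le1$. Suppose that both satisfy $\|U(t)\|_{C^{1,\alpha}}\le B$ and $c\ge B^{-1}$, and that $\|\omega(0)\|_{C^{1,\alpha}}\le B$. Then, with constants depending on $B$,
\begin{equation}\label{st1}
\|\omega(t)\|_{C^{1,\alpha}}\lesssim1,\qquad\|(U-U')(t)\|_{L^2}\lesssim\|(U-U')(0)\|_{L^2}.
\end{equation}
If $\omega(0)=\omega'(0)$, then also $\|(\omega-\omega')(t)\|_{L^2}\lesssim\|(U-U')(0)\|_{L^2}$.
\end{lemma}
\begin{proof}
The second bound in \eqref{st1} is the usual energy estimate, and it holds for $C^1$ solutions. We have
\[
\mathbf T\omega=\omega\cdot\partial v-\omega\dv v,\qquad\dv v=-\mathbf T\br .
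\]
Taking the curl shows that $\mathbf T(\curl\omega+\omega\times\partial\br)$ is a sum of terms $\partial v\,\partial\omega$ and $\partial v\,\partial v\,\partial\br$. Since $\dv\omega=0$, Schauder's estimate and Gronwall's inequality give the first bound.

Denote differences by a dot, and let $\mathcal R=\partial^2\Delta^{-1}$. Then $\partial\dot v-\mathcal R\dv\dot v$ is bounded in $L^2$ by $\|\dot\omega\|_{L^2}$, and $\dv\dot v=-\mathbf T\dot{\br}-\dot v\cdot\partial\br'$. By Calder\'on's commutator theorem, $[\mathbf T,\mathcal R]$ is bounded on $L^2$. As $\partial\omega'$ and $\mathbf T\omega$ are bounded, we get
\[
\big\|\mathbf T\big(\dot\omega+\omega\cdot(\mathcal R-1)\dot{\br}\big)\big\|_{L^2}\lesssim\|\dot\omega\|_{L^2}+\|\dot U\|_{L^2}.
\]
Gronwall's inequality gives the last claim.
\end{proof}

\begin{lemma}\label{conc}
Let $\cA\subset\R^d$ be a Borel set of standard Gaussian measure $p>0$. Let $\mathbb P_\cA$ and $\E$ refer to the measure conditioned on $\cA$. If $X:\cA\to\R$ is $1$-Lipschitz, then
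\[
\mathbb P_\cA\Big(|X-\E X|>\lambda+C\sqrt{\log(2/p)}\Big)\le2e^{-\lambda^2/2},\qquad\lambda\ge0,
\]
with an absolute constant $C$. If $X$ is the restriction of a linear form of norm at most $1$, then $|\E X|\le C\sqrt{\log(2/p)}$.
\end{lemma}
\begin{proof}
Extend $X$ to a $1$-Lipschitz function on $\R^d$, with Gaussian mean $x_0$. The Gaussian concentration inequality \cite{Le} gives $\mathbb P_\cA(|X-x_0|>\lambda)\le2p^{-1}e^{-\lambda^2/2}$. Hence $|\E X-x_0|\lesssim\sqrt{\log(2/p)}$, and both claims follow.
\end{proof}

\section{A bootstrap argument}
Fix $B\ge2$. From now on constants may depend on $B$, on $\alpha,\beta,s,\gamma,\bar\rho$, and on the bounds in \eqref{zeta} and \eqref{det}. Let $U^\ell$ be the smooth solution with data $P_{\le\ell}U_0$. Let $\cG(\ell,T)$ be the event that $U^\ell$ exists on $[0,T]$ and
\begin{equation}\label{boot}
\|U^\ell(t)\|_{\cZ}\le2B,\qquad c\ge(2B)^{-1},\qquad0\le t\le T .
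\end{equation}
It is a Borel condition on finitely many $g_j$. Since $\zeta$ is curl free, Lemma \ref{stab} applies on this event.

\begin{proposition}\label{p1}
There are $T_0>0$ and $N_0$ such that, for all $\ell$, all $T\le T_0$ and all dyadic $N_*\ge N_0$,
\begin{equation}\label{bad}
\mathbb P\big(\cG(\ell,T)\cap\{[U^\ell(T)]_{N_*}>1\}\big)\le N_*^{-10}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main} by Proposition \ref{p1}]
Let $\Omega_B$ be the event that the data $P_{\le\ell}U_0$ have $\cZ$ norm at most $B$ and sound speed at least $B^{-1}$ for all dyadic $\ell\ge B$. By Lemma \ref{cap}, these events exhaust $\{\min c|_{t=0}>0\}$ up to a null set.

Let $N_1$ be large and $T_*=N_1^{-3}$. Discard the events in \eqref{bad} for all dyadic $N_*\ge N_1$, all dyadic $\ell\le N_*^{10}$, and all $T\in N_*^{-3}\mathbb Z\cap[0,T_0]$. Their total probability is $O(N_1^{-1})$. For a remaining sample in $\Omega_B$ we prove $\cG(\ell,T_*)$ by induction on $\ell\ge B$.

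Suppose that $\cG(\ell,T)$ holds for some $T\le T_*$. Then $|\partial_tU^\ell|\lesssim1$, so
\[
[U^\ell(t)-U^\ell(t')]_K\lesssim K^{5/2}|t-t'| .
\]
Thus $c>(2B)^{-1}$ on $[0,T]$, and $[U^\ell(t)]_K\le B+1$ for $K<N_1$. Let $K\ge N_1$. If $\ell\le K^{10}$, comparison with the last grid time before $t$ gives $[U^\ell(t)]_K\le\frac32$. If $\ell>\ell':=K^{10}$, then $\|U^\ell(t)-U^{\ell'}(t)\|_{L^2}\lesssim K^{-10}$ by the induction hypothesis and \eqref{st1}. So $[U^\ell(t)]_K\le2$ by \eqref{cap1}.

This strictly improves \eqref{boot}. A smooth solution continues as long as its $C^1$ norm is bounded \cite{M}, so $\cG(\ell,T_*)$ follows by continuity.

By \eqref{st1} the sequence $U^\ell$ is Cauchy in $C_tL^2$. It is bounded in $L^\infty_tC^{1,\alpha}$, together with its vorticity. This proves existence, (1) and (3). Statement (2) is the standard energy estimate, and uniqueness follows from the $L^2$ estimate. Finally let $N_1\to\infty$, and then $B\to\infty$.
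\end{proof}

\section{Reduction to an estimate for the averaged flow}
\subsection{Averaging}
Let $\epsilon>0$ be small in terms of $\alpha$ and $s$, and let $N_*$ be large. Take a dyadic number $\Gamma\in[N_*^\epsilon,2N_*^\epsilon)$, and set
\[
M=\Gamma^{-3}N_*,\qquad\sigma=M^{-s-\frac32}.
\]
Fix $\ell$ and $T$, and write $U=U^\ell$. Freeze the $g_j$ with $\lambda_j\le M$. On the corresponding section of $\cG(\ell,T)$, Lemma \ref{stab} shows that
\begin{equation}\label{lip}
(g_j)_{\lambda_j>M}\longmapsto(U(t),\omega(t))\in L^2\times L^2\quad\text{is Lipschitz with constant }O(\sigma).
\end{equation}
We call a Borel subset $\cA$ of this section \emph{admissible} if its measure is at least $\frac12N_*^{-10}$, and any two of its solutions satisfy
\begin{equation}\label{diam}
\|U-U'\|_{L^\infty_{t,x}}\lesssim M^{-1-\alpha},\qquad\|\Pi^\perp(U-U')\|_{L^\infty_{t,x}}\lesssim M^{-2-\alpha}.
\end{equation}
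For admissible $\cA$ define
\[
\bar U=\E U,\qquad V=P_{\le M}\bar U,\qquad Z=U-V,\qquad\bar Z=P_{\le\Gamma M}\Pi(\bar U-V).
\]
By \eqref{boot}, \eqref{st1} and \eqref{diam}, $|Z|\lesssim M^{-1-\alpha}$ and
\begin{equation}\label{Zb}
|P_KZ|\lesssim\max(K,M)^{-1-\alpha},\qquad|P_K\Pi^\perp Z|\lesssim\max(K,M)^{-2-\alpha}.
\end{equation}

Put $Q^{\rm s}(X,X')=Q(X,X')+Q(X',X)$. Let $F=\Pi F$ be the smooth solution of the linear problem
\begin{equation}\label{F}
\partial_tF+\bar c\,\sE F+\Pi Q^{\rm s}(V+\bar Z,F)=0,\qquad F(0)=\E P_{\le\ell}\sum_{\lambda_j>M}a_jg_ju_j .
\end{equation}
It accounts for the bias that conditioning on $\cA$ creates in the data. The coefficient $V+\bar Z$ has bounded gradient. So the energy estimate and Lemma \ref{conc} give
\begin{equation}\label{Fb}
\|F(t)\|_{L^2}\lesssim\Gamma\sigma .
\end{equation}
Finally set
\[
R_K=P_K(\Pi\bar U-F),\qquad r_K=K\sup_{t\le T}\sup_e\|S_{e,K^{1/2}}R_K(t)\|_{L^\infty}.
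\]

\begin{proposition}\label{p2}
For each $\eta>0$ there are $T_0>0$ and $N_0$ with the following property. If $T\le T_0$, $N_*\ge N_0$ and $\cA$ is admissible, then $r_{N_*}\le\eta N_*^{-1-\alpha}$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{p1} by Proposition \ref{p2}]
If \eqref{bad} fails, some section $\cA_0$ of that event has measure larger than $N_*^{-10}$. By \eqref{lip}, the values $P_{\le M}U(t,x)$ and $P_{\le M}\Pi^\perp U(t,x)$ have Lipschitz constants $O(\sigma M^{3/2})$ and $O(\sigma M^{1/2})$. Apply Lemma \ref{conc} with $\lambda=\Gamma$ at a net of $N_*^{O(1)}$ points $(t,x)$. On a subset $\cA\subset\cA_0$ of at least half the measure, these values then vary by $O(\Gamma M^{-s})$ and $O(\Gamma M^{-s-1})$. We have $\Gamma M^{-s}\le M^{-1-\alpha}$, and the frequencies above $M$ are controlled by \eqref{boot} and \eqref{st1}. So $\cA$ is admissible.

The same argument on $\cA$, with \eqref{cap1} and \eqref{Fb}, gives a sample in $\cA$ for which
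\[
[U(T)-\bar U(T)]_{N_*}+[F(T)]_{N_*}\lesssim\Gamma\sigma N_*^{\frac52+\alpha}.
\]
The right side tends to $0$, because $\alpha<s-1$ and $\epsilon$ is small. Next, $[\Pi^\perp\bar U(T)]_{N_*}\lesssim N_*^{-1/2}$ by \eqref{st1}. By \eqref{cap2} and Proposition \ref{p2}, $[\Pi\bar U(T)-F(T)]_{N_*}\lesssim\eta$. For small $\eta$ we obtain $[U(T)]_{N_*}\le1$, which contradicts $\cA\subset\cA_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2} by Proposition \ref{p2}]
When $\zeta=0$, the argument of Section 3 gives a lifespan with the stated dependence. There is only one sample, so $\bar U=U$ and $F=0$. Proposition \ref{p2} then bounds $\Pi U^\ell$ in $\cX^\alpha$, and \eqref{st1} bounds $\Pi^\perp U^\ell$ in $C^{2,\alpha}$. These bounds pass to the limit. The Lipschitz dependence is \eqref{st1}.
\end{proof}

\subsection{Equations for the dyadic pieces}
From here on $q$, $v$ and $c$ refer to the smooth field $V$, which does not depend on the sample. Note that $c\ge(4B)^{-1}$. Define
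\[
\cL=\partial_t+v\cdot\partial+c\,\sE,\qquad W_K=P_K\Pi U,\qquad\mathcal B_KX=[\cL,P_K\Pi]X-P_K\Pi Q(X,V).
\]
For $K\ge16M$, Lemma \ref{comm} shows that $\mathcal B_KX$ is an average at scale $K^{-1}$ of products $\tau_{z_1}\partial V\,\tau_{z_2}P_{K'}X$ with $K/4\le K'\le4K$.

\begin{lemma}\label{eqs}
We have
\begin{equation}\label{Vb}
\|V\|_{C^{1,\alpha}}+\|\curl v\|_{C^{1,\alpha}}+\|\cL V\|_{C^{1,\alpha}}\lesssim1 .
\end{equation}
For $K\ge16M$ we have $|\cL W_K|\lesssim K^{-1-\alpha}+M^{-1-\alpha}K^{-\alpha}$, and
\begin{equation}\label{eqW}
\cL W_K=\mathcal B_K\Pi U-P_K\Pi Q(\Pi Z,\Pi Z)+e_K,\qquad|e_K|\lesssim K^{-2-\alpha}+M^{-2-\alpha}K^{-\alpha}\log M .
\end{equation}
For every $K$,
\begin{equation}\label{low}
|P_{\le K}\Pi Z|+|\cL P_{\le K}\Pi Z|\lesssim M^{-1-\alpha}\log M .
\end{equation}
Let $G=P_{\le\Gamma M}\Pi(U-\bar U)$ and $W_>=\sum_{K>\Gamma M}W_K$. For $K\ge16\Gamma M$,
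\begin{equation}\label{eqR}
\cL R_K=\big(\mathcal B_K-P_K\Pi Q^{\rm s}(\bar Z,\cdot)\big)\sum_{K/4\le K'\le4K}R_{K'}-\E P_K\Pi\big(Q^{\rm s}(G,W_>)+Q(W_>,W_>)\big)+\E e_K .
\end{equation}
\end{lemma}
\begin{proof}
Equation \eqref{sym} reads $\cL U=-Q(Z,U)$. Hence
\[
\cL V=\E\big([\cL,P_{\le M}]U-P_{\le M}Q(Z,U)\big).
\]
This is $O(M^{-1-\alpha})$ by Lemma \ref{comm}, and its frequencies are $O(M)$. So \eqref{Vb} holds.

For $K\ge16M$ we have $P_KQ(V,V)=0$, and therefore $\cL W_K=\mathcal B_KU-P_K\Pi Q(Z,Z)$. Let $e_K$ collect the terms which contain $\Pi^\perp U$ or $\Pi^\perp Z$. The bounds for $\cL W_K$ and $e_K$ follow from \eqref{Zb}, because in each product one factor has frequency $\gtrsim K$.

To get \eqref{low}, sum the dyadic pieces. Below $16M$ use $|Z|+|\cL Z|\lesssim M^{-1-\alpha}$ and Lemma \ref{comm}. Above $16M$ use $P_K\Pi Z=W_K$.

Finally, \eqref{F} gives $\cL P_KF=\mathcal B_KF-P_K\Pi Q^{\rm s}(\bar Z,F)$. Subtract this from the average of \eqref{eqW}, and insert $\Pi Z=\bar Z+G+W_>$. This gives \eqref{eqR}.
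\end{proof}

\section{Regularity of the characteristic hypersurface}
We regard all functions as periodic on $\R^3$. Fix $t_0\le T$, a point $x_0$ and a unit vector $e$. Let $\Sigma_{t_0}$ be the plane through $x_0$ with normal $e$. Move it backwards in time along the sound rays
\begin{equation}\label{ray}
\dot x=v+cn,\qquad\dot n=-(1-n\otimes n)\big(\partial c+n_i\,\partial v^i\big).
\end{equation}
This gives surfaces $\Sigma_t$, $0\le t\le t_0$, with unit normal $n$. Their union $\Sigma$ is a characteristic hypersurface for $\cL$, with generator $L=\partial_t+(v+cn)\cdot\partial$. Let $\Delta_\Sigma$ be the Laplacian of $\Sigma_t$, and let $H=\dv_{\Sigma_t}n$ be its mean curvature.

\subsection{The equations along $\Sigma$}
For a smooth $\R^4$-valued function $W$ define, on $\Sigma$,
\[
\nu[W]=-(\sE+n\cdot\partial)W .
\]
Since $L=\cL+c(n\cdot\partial-\sE)$, we have
\begin{equation}\label{ch1}
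LW=c\,\nu[W]+2c\,n\cdot\partial W+\cL W .
\end{equation}
Apply the same formula for $L$ to $\partial_jW$. Using \eqref{ray} and $\Delta-n^in^j\partial_i\partial_j=\Delta_\Sigma+H\,n\cdot\partial$, we find
\begin{equation}\label{ch2}
L\nu[W]=c\Delta_\Sigma W+c(\sE^2-\Delta)W+\nu[\cL W]+cH\,n\cdot\partial W+\mathsf a(n)(\partial V,\partial W).
\end{equation}
Here $\mathsf a(n)$ is a bilinear form which depends polynomially on $n$. Also $(\sE^2-\Delta)(q,v)=(0,\curl\curl v)$.

\subsection{The estimate of the curvature}
Let $X(t)$ be the ray through $x_0$. Let $O(t)$ be a rotation which sends $(0,0,1)$ to the normal at $X(t)$, chosen to depend smoothly on that normal. Then $|\dot O|\lesssim1$.

\begin{proposition}\label{geo}
If $T$ is small, then $\Sigma_t=\{X(t)+O(t)(y,\Phi(t,y)):y\in\R^2\}$ with $\Phi$ smooth and
\[
\Phi(t,0)=0,\qquad\nabla_y\Phi(t,0)=0,\qquad\|\nabla_y\Phi(t)\|_{C^{1,\alpha}}\lesssim1 .
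\]
The function $\kappa=H+c^{-1}\big(\frac{\gamma-1}2,n\big)\cdot\nu[V]$ satisfies $\|\kappa(t)\|_{C^\alpha}+\|L\kappa(t)\|_{C^\alpha}\lesssim1$.
\end{proposition}
\begin{proof}
By \eqref{ray}, $|n-e|\lesssim T$. So $\Sigma_t$ is the graph of a smooth function $\Psi$ over $e^\perp$, with $|\nabla\Psi|\lesssim T$, for as long as $\nabla^2\Psi$ stays bounded. Let $\mathrm{I\!I}$ be its second fundamental form. The first variation of the mean curvature under the velocity $v+cn$ is
\[
LH=-\Delta_\Sigma c-n\cdot\Delta_\Sigma v-c|\mathrm{I\!I}|^2-2\,\mathrm{I\!I}:\partial v .
\]
By \eqref{ch2} with $W=V$, the two Laplacians cancel in $L\kappa$. What remains is a polynomial in $\mathrm{I\!I}$, $\partial V$, $\cL V$, $\partial\cL V$ and $\curl\curl v$, with coefficients that are smooth in $(V,n)$.

Suppose that $\|\nabla^2\Psi\|_{C^\alpha}\le\Theta$ on $[t,t_0]$. The rays then form a Lipschitz flow on $\Sigma$. So \eqref{Vb} gives $\|L\kappa\|_{C^\alpha}\le C(\Theta)$ and $\|\kappa\|_{C^\alpha}+\|H\|_{C^\alpha}\le C+C(\Theta)T$. We have $\Delta\Psi=-H+O(|\nabla\Psi|^2)\nabla^2\Psi$. Schauder's estimate yields $\|\nabla^2\Psi\|_{C^\alpha}\le C'+C'(\Theta)T$, with $C'$ independent of $\Theta$. Take $\Theta=2C'$ and $T$ small. The bound then holds on $[0,t_0]$ by continuity, and a small rotation gives the statement for $\Phi$.
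\end{proof}

\subsection{Coefficients and potentials}
We use $(t,y)$ as coordinates on $\Sigma$. Then $L=\partial_t+b\cdot\nabla_y$, where $b$ consists of the first two components of
\[
O^{-1}(v+cn-\dot X)-O^{-1}\dot O\,(y,\Phi).
\]
In particular $b(t,0)=0$. The induced metric is $\mathsf h=1+\nabla_y\Phi\otimes\nabla_y\Phi=1+O(|y|^2)$.

The letter $\phi$ denotes any \emph{coefficient}, that is, a smooth function of $(V,\nabla_y\Phi,O)$. Thus $\|\phi\|_{C^{1,\alpha}_y}+|L\phi|\lesssim1$. The letter $\cV$ denotes any \emph{potential}, that is, a finite sum of terms $\phi\,\partial V$, terms $\phi\nabla_y^2\Phi$, and functions bounded in $L^\infty_tC^{1,\alpha}_y$. Both $\nabla_y\phi$ and $\nabla_yb$ are potentials. For $W=\Pi W$, \eqref{ch2} becomes
\begin{equation}\label{ch3}
L\nu[W]=\dv_y(c\,\mathsf h^{-1}\nabla_yW)+\nu[\cL W]+\cV\,\partial W .
\end{equation}

A \emph{multiplier of scale $\mu$} is an operator $m=\mathsf m(D_y/\mu)$ with $\mathsf m\in C_c^\infty(\R^2)$. It acts on restrictions to $\Sigma$. It is \emph{annular} if $\mathsf m$ vanishes near $0$. Only finitely many symbols $\mathsf m$ will occur, and constants may depend on them. We write $P^y_\mu$ and $P^y_{\le\mu}$ for the Littlewood--Paley multipliers in $y$. Since $\nabla_yb$ is bounded, $[L,m]$ is bounded on $L^\infty$.

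Fix a dyadic number $N\in[\Gamma^2M,\Gamma^4M]$. In pointwise bounds on $\Sigma$, the symbols $\lesssim$ and $O(\cdot)$ now allow a fixed power of $\langle N^{1/2}y\rangle$. Multipliers of scale at least $N^{1/2}$, and their commutators with $L$, preserve such bounds. At the end we shall only use $y=0$.

Let $Y=\partial\Pi\sum_{K>N^{1/2}}P_KV$. By \eqref{Vb} and Lemma \ref{comm},
\begin{equation}\label{Y}
\|Y\|_{L^\infty}+\|\cL Y\|_{L^\infty}\lesssim N^{-\alpha/2}.
\end{equation}

\begin{lemma}\label{pot}
Let $m$ be annular of scale $\mu\ge N^{1/2}$. Then
\[
m\cV=\sum\phi\,m'Y+\sum\phi\,m'\kappa+O\big(N^{-\alpha/2}(\mu^{-1}+N^{-1}+N\mu^{-2})\big),
\]
with finite sums and annular multipliers $m'$ of scale $\mu$. Moreover $|m'\kappa|+|Lm'\kappa|\lesssim N^{-\alpha/2}$.
\end{lemma}
\begin{proof}
If $f\in C^\alpha$, then $m(\phi f)=\phi\,mf+O(\mu^{-1-\alpha})$. If $f\in C^{1,\alpha}$, then $mf=O(\mu^{-1-\alpha})$. So it is enough to consider $\partial V$ and $\nabla_y^2\Phi$.

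The function $\partial V-Y$ is the sum of a vortical part bounded in $C^{1,\alpha}$ and a low frequency part with $C^2$ norm $O(N^{1-\alpha/2})$. This settles $\partial V$.

Next, $m\nabla_y^2\Phi=m'\Delta_y\Phi$, and
\[
\Delta_y\Phi=-\kappa+\phi\,\partial V+\phi'\nabla_y^2\Phi,\qquad|\phi'|\lesssim|y|^2 .
\]
The last term contributes $O(N^{-1}\mu^{-\alpha}+\mu^{-1-\alpha})$. The bounds for $m'\kappa$ follow from Proposition \ref{geo}, since $m'$ and $[L,m']$ annihilate constants.
\end{proof}

\section{Bilinear estimates on the characteristic hypersurface}
We write $\lessapprox$ for a bound $\lesssim$ which also allows a factor $\Gamma^C$, and a factor $\langle Mz\rangle^C$ if a translate $\tau_z$ is involved. These exponents $C$ depend only on $\alpha$, and not on $\epsilon$. Logarithms of $N$ are absorbed by $\Gamma$. All averages are at scale $M^{-1}$ or smaller, so they preserve such bounds.

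Throughout, $K\ge N$, and multipliers have scale
\[
\mu=K\theta,\qquad N^{-1/2}\le\theta\lesssim1 .
\]
Frequencies between $M$ and $N$ are treated as equal to $N$, which costs only powers of $\Gamma$. We often use that, for $a\le2$ and $\theta\ge\theta_0\ge N^{-1/2}$,
\begin{equation}\label{mono}
\theta^{a-2}/N\le\theta_0^2\,\theta^{a-2}\le\theta_0^a .
\end{equation}

\subsection{Waves and their defects}
\begin{definition}
Let $a\in\{0,1,2\}$. A function $W$ has \emph{type $a$ at frequency $K$, with amplitude $A$}, if its spectrum lies in $\{|\xi|\lesssim K\}$ and
\[
\|S_{e,K\theta}W(t)\|_{L^\infty}\le A\theta^a\qquad\text{for all }t,\ e\text{ and }\theta\ge N^{-1/2}.
\]
It is a \emph{wave} if in addition $W=\Pi W$ and $\|\cL W\|_{L^\infty}\le AK/N$.
\end{definition}
We have
\begin{equation}\label{tr}
\cL\tau_zW=\tau_z\cL W+Q(V-\tau_zV,\tau_zW).
\end{equation}
So translates of a wave are waves with amplitude $\lessapprox A$. The same holds for $K^{-1}\partial W$, which is an average of translates.

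\begin{lemma}\label{res}
Let $W$ have type $a$ and amplitude $1$. Then
\begin{equation}\label{res1}
|m(\phi W)|\lesssim\theta^a,\qquad|m(\phi W)-\phi\,mW|\lesssim\theta^{a-2}/K .
\end{equation}
If instead $m$ is annular of scale $\mu\ge C_1K$, with $C_1$ large, then $|m(\phi W)|\lesssim\mu^{-1}$.
\end{lemma}
\begin{proof}
First let $w$ be the restriction of $W$ to a tangent plane of $\Sigma_t$. The type bound gives $\|P^y_{\le\mu'}w\|_{L^\infty}\lesssim(\mu'/K)^a$ for $\mu'\ge\mu$. Let $\psi$ be supported in the unit disc. Its dyadic piece of frequency $\lambda$ has $L^1$ norm $O(\lambda^{-2-\alpha}\|\psi\|_{C^{2,\alpha}})$. Since $a\le2$, it follows that
\[
\Big|\int\mu^2\psi(\mu(y-y_0))\,w(y)\,dy\Big|\lesssim\theta^a\|\psi\|_{C^{2,\alpha}} .
\]
By Bernstein's inequality the same holds for $(CK)^{-j}\partial^jW$, uniformly in $j$.

Let $\tilde\Phi$ be $\Phi$ minus its affine part at $y_0$. On $\Sigma_t$ we have $W=\sum_j\tilde\Phi^j\,\partial_*^jW/j!$, where $\partial_*$ is the derivative in the direction $O(t)(0,0,1)$, evaluated on the tangent plane at $y_0$. Since $K\le\mu^2$, the function $K\tilde\Phi(y_0+\cdot/\mu)$ is bounded in $C^{2,\alpha}$ on the unit disc. So the last estimate holds on $\Sigma_t$ as well. A partition of unity applied to the kernel of $m$ gives $|mW|\lesssim\theta^a$.

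For the commutator, split $W$ in $y$-frequency. The part $P^y_{\le C\mu}W$ contributes $O(\mu^{-1}\theta^a)$. A piece of frequency $\mu'>C\mu$ meets only the part of $\phi$ of comparable frequency, and contributes $O(\mu'^{-1-\alpha}\min(1,\mu'/K)^a)$. The sum is $O(\theta^{a-2}/K)$. This proves \eqref{res1}.

If $\mu\ge C_1K$, then $m$ annihilates $w$. Also $\phi W=\phi(y_0)w+O(|y-y_0|+K|y-y_0|^2)$. This gives the last claim.
\end{proof}

\begin{definition}
We write $\cE_{K,\theta}(a,\delta)$ for any function on $\Sigma$ of the form
\[
L\varphi+\psi,\qquad|\varphi|\lessapprox\theta^{a-2}/K,\quad|\psi|\lessapprox\theta^a+\delta .
\]
Let $\cD_mW=L\,m\nu[W]-c\,\Delta_ymW$. A wave of type $a$ and amplitude $A$ has \emph{defect $\delta$} if
\[
\cD_m\tau_zW=A\,\frac{K^2}N\,\cE_{K,\theta}(a,\delta)\qquad\text{for all }z,\ \theta\text{ and }m .
\]
\end{definition}
The class $\cE_{K,\theta}(a,\delta)$ is preserved by coefficients and by multipliers, because $L\phi$ and $[L,m]$ are bounded.

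By \eqref{ch3},
\begin{equation}\label{DR}
\cD_mW=m\nu[\cL W]+\mathcal N_mW,
\end{equation}
where
\[
\mathcal N_mW=m(\cV\partial W)+[b\cdot\nabla_y,m]\nu[W]+\big(m\dv_y(c\,\mathsf h^{-1}\nabla_yW)-c\Delta_ymW\big).
\]
In the last two terms, move one derivative onto the kernel of $m$. Since $|c\,\mathsf h^{-1}(y')-c(y)|\lesssim|y-y'|+|y'|^2$, we obtain
\begin{equation}\label{triv}
|\cD_mW|(y)\lesssim\int\frac{\mu^2}{\langle\mu(y-y')\rangle^{10}}\Big(|\partial\cL W|+\frac KN|\partial W|\Big)(y')\,dy' .
\end{equation}
In particular, \emph{every wave has defect $1$}.

\subsection{Products of waves}
\begin{proposition}\label{bil}
Let $W_1,W_2$ be waves at frequency $K$ with amplitude $1$, types $a_1,a_2$ and defects $\delta_1,\delta_2$. Suppose that $a=a_1+a_2\in\{1,2\}$. Let $N\le K_0\lesssim K$, and let $k$ be the kernel of a smooth Fourier multiplier $P$ adapted to $\{|\xi|\simeq K_0\}$. Let $m_0$ have scale $K_0\theta_0$, with $N^{-1/2}\le\theta_0\lesssim1$. Then
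\begin{equation}\label{b1}
m_0\big(\phi\,P(W_1W_2)\big)=\frac K{K_0}\,\cE_{K_0,\theta_0}\big(a,\ \theta_0^{a_1}\delta_2+\theta_0^{a_2}\delta_1\big).
\end{equation}
The same holds for
\begin{equation}\label{b2}
m_0\Big(\phi\int k(z)\,(m_1\tau_zW_1)(m_2\tau_zW_2)\,dz\Big)
\end{equation}
whenever $m_1,m_2$ have scale $K\theta$ with $\theta\ge\theta_0$, and one of them is annular.
\end{proposition}
\begin{proof}
Write $\cE$ for the class in \eqref{b1}. We begin with \eqref{b2}, and assume that $m_2$ is annular. Call $L\varphi+\psi$ \emph{acceptable} if
\[
|\varphi|\lessapprox\theta^{a-2},\qquad|\psi|\lessapprox\frac K{N\theta^2}\big(\theta^a+\theta^{a_1}\delta_2+\theta^{a_2}\delta_1\big).
\]
This property is preserved by coefficients. By \eqref{mono}, acceptable functions are of the form $K\cE$. We write $\equiv$ for equality up to acceptable functions.

\textbf{Step 1: the normal derivative of a product.}
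Put $w_i=m_iW_i$ and $\nu_i=m_i\nu[W_i]$. By Lemma \ref{res}, $|w_i|\lesssim\theta^{a_i}$ and $|\nu_i|\lesssim K\theta^{a_i}$. Applying $m_i$ to \eqref{ch1} gives
\[
2m_i(n\cdot\partial W_i)=c^{-1}Lw_i-\nu_i+O\big(\tfrac KN\theta^{a_i-2}\big).
\]
Since $L(w_1w_2)$ is acceptable, it follows that
\begin{equation}\label{s1}
2m_1(n\cdot\partial W_1)\,w_2+2w_1\,m_2(n\cdot\partial W_2)\equiv-(\nu_1w_2+w_1\nu_2).
\end{equation}
Let $\tilde\nu_2=\Delta_y^{-1}\nu_2$. Then
\begin{equation}\label{s2}
\nu_1w_2+w_1\nu_2=\nu_1w_2+(\Delta_yw_1)\tilde\nu_2+\dv_y\big(w_1\nabla_y\tilde\nu_2-\tilde\nu_2\nabla_yw_1\big).
\end{equation}
Use the definition of the defect for the multipliers $m_1$ and $\mu^2\Delta_y^{-1}m_2$. It provides $\nu_1^\natural$ and $\tilde\nu_2^\natural$ with
\begin{align*}
|\nu_1^\natural-\nu_1|&\lessapprox\tfrac KN\theta^{a_1-2},&|L\nu_1^\natural-c\Delta_yw_1|&\lessapprox\tfrac{K^2}N(\theta^{a_1}+\delta_1),\\
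\mu^2|\tilde\nu_2^\natural-\tilde\nu_2|&\lessapprox\tfrac KN\theta^{a_2-2},&\mu^2|L\tilde\nu_2^\natural-cw_2|&\lessapprox\tfrac{K^2}N(\theta^{a_2}+\delta_2).
\end{align*}
In particular $|\nu_1^\natural|\lessapprox K\theta^{a_1}$ and $|\tilde\nu_2^\natural|\lessapprox K\theta^{a_2}\mu^{-2}$. The Leibniz rule now gives
\begin{equation}\label{s3}
\nu_1w_2+(\Delta_yw_1)\tilde\nu_2\equiv c^{-1}L(\nu_1^\natural\tilde\nu_2^\natural)\equiv0 .
\end{equation}

\textbf{Step 2: an arbitrary derivative.}
On $\Sigma_t$ we can write $\partial_j=n_j\,n\cdot\partial+\phi\cdot\nabla_y$. By \eqref{res1}, moving these coefficients through $m_i$ produces acceptable errors. We also use \eqref{res1} to move $n$ out of $\tilde\nu_2$ and $\nabla_y\tilde\nu_2$ in the divergence term of \eqref{s2}. Then \eqref{s1}--\eqref{s3} give
\begin{equation}\label{s4}
(m_1\partial_jW_1)\,w_2+w_1\,(m_2\partial_jW_2)\equiv\frac1\theta\sum\phi\,\dv_y\Big(\phi'\,(m_1'W_1)(m_2'W_2')+O\big(\theta^{a-2}/K\big)\Big).
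\end{equation}
Here the sum is finite, $m_1'$ and $m_2'$ have scale $K\theta$, $m_2'$ is annular, and $W_2'$ is $W_2$ or $K^{-1}\partial W_2$. The same identity holds for the translates $\tau_zW_i$, with polynomial weights in $z$.

\textbf{Step 3: two integrations by parts.}
Write $k=K_0^{-1}\sum_j\partial_jk_j$, where the $k_j$ are kernels of the same kind. Integrate by parts in $z$ in \eqref{b2}, and apply \eqref{s4}. For the divergence use
\[
m_0(\phi\dv_yf)=K_0\theta_0\,m_0'(\phi f)-m_0(\nabla_y\phi\cdot f).
\]
The term with $\nabla_y\phi$ and the remainder in \eqref{s4} contribute $\lessapprox\theta^{a-2}/N\le\theta_0^a$. Thus \eqref{b2} equals $\frac K{K_0}\cE$ plus $\theta_0/\theta$ times a finite sum of expressions of the form \eqref{b2}.

Repeat this once. What is left is $\lessapprox(\theta_0/\theta)^2\theta^a\le\theta_0^a$, by Lemma \ref{res}. This proves the claim for \eqref{b2}.

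\textbf{Step 4: summation.}
We have $P(W_1W_2)=\int k(z)\,\tau_zW_1\,\tau_zW_2\,dz$. On $\Sigma$, and omitting $\tau_z$,
\[
W_1W_2=P^y_{\le K\theta_0}W_1\,P^y_{\le K\theta_0}W_2+\sum_{\mu>K\theta_0}\big(P^y_{\le\mu}W_1\,P^y_\mu W_2+P^y_\mu W_1\,P^y_{\le\mu/2}W_2\big).
\]
By Lemma \ref{res}, the first term is $O(\theta_0^a)$, and the terms with $\mu\ge C_1K$ add up to $O(K^{-1})$. Each of the other $O(\log N)$ terms leads to \eqref{b2}.
\end{proof}

\subsection{Terms containing the medium}
\begin{proposition}\label{med}
Let $W$ be a wave of type $a\in\{1,2\}$, amplitude $1$ and defect $\delta$. Suppose that its spectrum lies in $\{|\xi|\simeq K,\ |\xi|\ge8M\}$.

$(1)$ We have $\mathcal N_mW=O\big(\frac{K^2}N\theta^a\big)+KN^{-\alpha/2}\,\cE_{K,\theta}(a,\delta)$.

$(2)$ An average of products $\tau_{z_1}\partial V\,\tau_{z_2}W$ can be written as $f_0+N^{-\alpha/2}f_1$. Here $f_0$ has type $a$ and amplitude $O(1)$, and $m(\phi\,\tau_zf_1)=\cE_{K,\theta}(a,\delta)$.

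The two bounds $O(\cdot)$ contain no power of $\Gamma$.
\end{proposition}
\begin{proof}
By \eqref{Y}, $Y$ is a wave of type $0$, with amplitude $O(N^{-\alpha/2})$ and defect $1$. The sum of a frequency of $Y$ and a frequency of $W$ has size $\simeq K$. For a suitable $k$ with $K_0=K$, we therefore have
\[
Y(x)W(x')=\int k(z)\,\tau_zY(x)\,\tau_zW(x')\,dz .
\]
So Proposition \ref{bil} applies to $YW$ and to $(m_1Y)(m_2W)$, and in both cases it gives $N^{-\alpha/2}\cE_{K,\theta}(a,\delta)$.

(2) It remains to see that multiplication by $\partial V-Y$ preserves type $a$. If $f$ has frequencies $\lesssim K'$, then $S_{e,\mu}(fW)$ involves only $S_{e,C(\mu+K')}W$. For $K'\le N^{1/2}\le\mu$ this is enough. For $K'>N^{1/2}$ only the vortical part of $V$ is left, and it contributes at most
\[
C\sum_{K'\lesssim M}K'^{-1-\alpha}\Big(\frac{\mu+K'}K\Big)^a\lesssim\theta^a+K^{-1}\lesssim\theta^a .
\]

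(1) In the three terms of $\mathcal N_mW$, split $\partial W$, $\nu[W]$ and $W$ in $y$-frequency. The parts $P^y_{\le C\mu}$ contribute $O(\frac{K^2}N\theta^a)$, by Lemma \ref{res} and the kernel bounds behind \eqref{triv}.

A piece of frequency $\mu'=K\theta'>C\mu$ is annihilated by $m$. It meets only the parts of $\cV$, $b$ and $c\,\mathsf h^{-1}$ of comparable frequency. Since $\nabla_yb$ and $\nabla_y(c\,\mathsf h^{-1})$ are potentials, it contributes bounded multiples of
\[
K\,m'\big(m_1\cV\cdot m_2(\phi W')\big).
\]
Here $m'$ has scale $\mu$, the multipliers $m_1,m_2$ are annular of scale $\mu'$, and $W'$ is $W$ or $K^{-1}\partial W$. Note that $|m_1\cV|\lesssim N^{-\alpha/2}$. By Lemma \ref{res} and \eqref{mono}, we may therefore discard the range $\mu'\ge C_1K$ and move $\phi$ outside $m_2$. For each of the remaining $O(\log N)$ scales, insert Lemma \ref{pot}.

The terms with $Y$ were treated above. The remainder in Lemma \ref{pot} is $O(N^{-\alpha/2}/(N\theta'^2))$, and $|m_2W'|\lesssim\theta'^a$. So \eqref{mono} handles their product.

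For the terms with $\kappa$, put $\tilde m=\Delta_y^{-1}m_2$. Then
\[
c\,m_2W'=L\,\tilde m\nu[W']-\cD_{\tilde m}W'=L\varphi+\psi,\qquad|\varphi|\lessapprox\frac{\theta'^{a-2}}K,\quad|\psi|\lessapprox\frac{\theta'^a+\delta}{N\theta'^2}.
\]
Hence $m_2W'=\cE_{K,\theta}(a,\delta)$. The factor containing $\kappa$ and its derivative along $L$ are $O(N^{-\alpha/2})$, so the product is $N^{-\alpha/2}\cE_{K,\theta}(a,\delta)$.
\end{proof}

\begin{corollary}\label{imp}
Let $W$ be as in Proposition \ref{med}. Suppose that
\[
m(\phi\,\tau_z\cL W)=\tfrac KN\,\cE_{K,\theta}(a,N^{-\alpha/2}\delta)\qquad\text{for all }z,\ \theta,\ m\text{ and }\phi .
\]
Then $W$ has defect $N^{-\alpha/2}\delta$.
\end{corollary}
\begin{proof}
The last term in \eqref{tr} is $K|z|$ times an average as in Proposition \ref{med}(2), and $K|z|\lessapprox K/N$. So $\cL\tau_zW$ satisfies the same hypothesis as $\cL W$. Now use \eqref{DR} for $\tau_zW$, together with Proposition \ref{med}(1).
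\end{proof}

\section{Proof of Proposition \ref{p2}}
Let $j_0=\lceil2/\alpha\rceil$. A defect $N^{-j_0\alpha/2}\le N^{-1}$ is the same as defect $0$, because $N^{-1}\lesssim\theta^a$. Steps 1--4 concern a fixed dyadic $N\in[\Gamma^2M,\Gamma^4M]$, and the bounds are uniform in $\Sigma$.

\textbf{Step 1: the high frequencies of the solution.}
By \eqref{boot} and Lemma \ref{eqs}, for $K\ge16M$ the function $W_K$ is a wave of type $1$ with amplitude $\lessapprox K^{-1-\alpha}$. This is uniform on $\cA$. We claim that for $j\le j_0$ it has defect $N^{-j\alpha/2}$ whenever $K\ge4^{j+5}M$.

For $j=0$ this is \eqref{triv}. Suppose that the claim holds for $j$, and put $\delta=N^{-j\alpha/2}$. Let $K\ge4^{j+6}M$. We verify the hypothesis of Corollary \ref{imp} for $K^{1+\alpha}W_K$, term by term in \eqref{eqW}.

The term $\mathcal B_K\Pi U$ is covered by Proposition \ref{med}(2). The error satisfies $K^{1+\alpha}|e_K|\lessapprox K/N^2$, which is small enough.

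In $P_K\Pi Q(\Pi Z,\Pi Z)$, consider first the products of $P_{\le K/16}\Pi Z$ with $W_{K'}$, where $K/4\le K'\le4K$. By \eqref{low}, the first factor is a wave of type $0$ with amplitude $\lessapprox N^{-1-\alpha}$. The derivative in $Q$ costs $K$. So \eqref{b1} gives $\frac KNN^{-\alpha}\cE_{K,\theta}(1,\delta)$.

In all other products both factors are waves of type $1$, with comparable frequencies $K'\gtrsim K$. We use \eqref{b1} with $\delta_1=\delta_2=1$, and obtain
\[
K^{1+\alpha}\sum_{K'\gtrsim K}K'^{-1-2\alpha}\,\frac{K'}K\,\cE_{K,\theta}(2,2\theta)=\cE_{K,\theta}(1,0).
\]
This proves the claim. In particular, $W_K$ has defect $0$ for all $K>\Gamma M$.

\textbf{Step 2: the fluctuation of the low frequencies.}
Let $U^\flat=P_{\le\Gamma M}\Pi U$, so that $G=U^\flat-\E U^\flat$. We have
\[
\cL U^\flat=[\cL,P_{\le\Gamma M}\Pi]U-P_{\le\Gamma M}\Pi\,Q(Z,U).
\]
For two samples, $Q(Z,U)-Q(Z',U')=Q(U-U',U)+Q(Z',U-U')$. In the last term move the derivative outside the product, and use $\Gamma M|Z'|+|\partial Z'|\lesssim1$. By \eqref{lip} and Lemma \ref{comm}, the pair $(U^\flat,\cL U^\flat)(t)\in L^2\times L^2$ is Lipschitz on $\cA$ with constant $\lessapprox\sigma$. By \eqref{tr}, the same is true for the translates of $U^\flat$.

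A function $f$ with frequencies $O(N)$ has $L^2$ norm $O(N^{1/2}\|f\|_{L^2(\T^3)})$ on each unit disc of $\Sigma_t$. So \eqref{triv} and the Cauchy--Schwarz inequality show that $\cD_m\tau_zU^\flat(t,y)$ has Lipschitz constant $\lessapprox\sigma\mu N^{3/2}$, where $\mu=N\theta$. Here it matters that $\cL$ and $\Sigma$ do not depend on the sample. Lemma \ref{conc} and \eqref{cap1} now give, pointwise,
\[
\E|S_{e,N\theta}G|\lessapprox N^{-s}\theta,\qquad\E|\cL G|\lessapprox N^{-s},\qquad\E|\cD_m\tau_zG|\lessapprox N^{1-s}\theta .
\]
Thus $G$, as a function with values in $L^1(\cA)$, is a wave of type $1$ with amplitude $\lessapprox N^{-s}$ and defect $0$.

The proofs of Lemma \ref{res} and Proposition \ref{bil} use only explicit linear and bilinear identities and the triangle inequality. They apply unchanged when one factor takes values in $L^1(\cA)$ and the other in $L^\infty(\cA)$.

For $K\simeq N$ let $h_K=\E P_K\Pi\big(Q^{\rm s}(G,W_>)+Q(W_>,W_>)\big)$. All factors here have type $1$ and defect $0$. Since $s>1+\alpha$, we have $|h_K|\lessapprox N^{-1-2\alpha}$, and \eqref{b1} gives
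\begin{equation}\label{h}
m(\phi\,\tau_zh_K)=\Big(N^{-s-\alpha}+\sum_{K'\ge N}K'^{-1-2\alpha}\frac{K'}N\Big)\cE_{N,\theta}(2,0)=N^{-1-2\alpha}\,\cE_{N,\theta}(2,0).
\end{equation}

\textbf{Step 3: the averaged flow.}
Let $J=4^{j_0+3}$, and put
\[
\bar r_N=N^{-1-\alpha}+\max_{N/J\le K\le JN}r_K .
\]
We take $\epsilon$ so small that every power of $\Gamma$ which occurs is at most $N^{\alpha/4}$. This is possible because the exponents depend only on $\alpha$.

By \eqref{cap2} and \eqref{eqR}, each $R_K$ with $4N/J\le K\le JN/4$ is a wave of type $2$ at frequency $N$, with amplitude $O(\bar r_N)$. Suppose that the waves $R_{K'}$ on the right of \eqref{eqR} have defect $\delta$. We treat the terms of \eqref{eqR} as follows.
\begin{itemize}
\item For $\mathcal B_K$ we use Proposition \ref{med}(2).
\item By \eqref{low}, $\bar Z$ is a wave of type $0$ with amplitude $\lessapprox N^{-1-\alpha}$. For its term we use \eqref{b1}.
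\item For $h_K$ we use \eqref{h}.
\item Since $|e_K|\lesssim N^{-2-\alpha}$, the error has type $2$ and amplitude $O(N^{-1-\alpha})$.
\end{itemize}
The result is
\begin{equation}\label{LR}
\cL R_K=\bar r_N\big(f_0+N^{-\alpha/2}f_1\big),\qquad m(\phi\,\tau_zf_1)=\cE_{N,\theta}(2,\delta),
\end{equation}
where $f_0$ has type $2$ and amplitude $O(1)$, with no power of $\Gamma$. By Corollary \ref{imp}, $R_K$ has defect $N^{-\alpha/2}\delta$.

Start from $\delta=1$, and shrink the range of $K$ by a factor $4$ on each side at every step. After $j_0$ steps, $R_K$ has defect $0$ for $N/4\le K\le4N$. Then \eqref{LR} holds for $K=N$ with $\delta=0$.

\textbf{Step 4: integration along the central ray.}
Take $m=P^y_{\le N^{1/2}}$, so that $\theta=N^{-1/2}$. Lemma \ref{res} gives $|\Delta_ymR_N|\lesssim\bar r_N$. By \eqref{DR}, \eqref{LR} and Proposition \ref{med}(1),
\[
L\,m\nu[R_N]=O(\bar r_N)+N^{-\alpha/2}\,\bar r_N\,(L\varphi+\psi),\qquad|\varphi|+|\psi|\lessapprox1 .
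\]
At $y=0$ we have $L=\partial_t$, and we integrate from $0$ to $t_0$.

By the choice of $F(0)$, we have $R_N(0)=P_N\Pi P_{\le\ell}U_*$. This has type $2$ and amplitude $O(N^{-1-\beta})$. Hence $|m\nu[R_N]|\lesssim N^{-1-\beta}$ at $t=0$.

At $t=t_0$ the surface is a plane, and $m$ acts on it as $S_{e,N^{1/2}}$. Therefore
\[
\big|S_{e,N^{1/2}}(\sE+e\cdot\partial)R_N(t_0,x_0)\big|\lesssim N^{-1-\beta}+(T+N^{-\alpha/4})\,\bar r_N .
\]
This holds for all $t_0$, $x_0$ and $e$. Subtracting the expressions for $e$ and $-e$ removes $\sE$. On the spectrum of $S_{e,N^{1/2}}R_N$ we have $|e\cdot\xi|\simeq N$. We conclude that
\begin{equation}\label{rec}
r_N\le CN^{-1-\beta}+C(T+N^{-\alpha/4})\,\bar r_N,\qquad\Gamma^{-1}N_*\le N\le\Gamma N_* .
\end{equation}

\textbf{Step 5: conclusion.}
Let $\mathsf w_K=\min(K/N_*,N_*/K)^{4/\epsilon}$. Let $\mathsf r$ be the maximum of $\mathsf w_Kr_K$ over $N_*/(J\Gamma)\le K\le J\Gamma N_*$. In this range $r_K\lesssim N_*$, by \eqref{boot} and \eqref{Fb}. Outside the range of \eqref{rec} we have $\mathsf w_K\le N_*^{-4}$. Hence \eqref{rec} gives
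\[
\mathsf r\le CN_*^{-1-\beta}+C(T+M^{-\alpha/4})\big(N_*^{-1-\alpha}+J^{4/\epsilon}\,\mathsf r\big).
\]
The constants do not depend on $T$, $N_*$, $\ell$ or $\cA$. For small $T$ and large $N_*$ the last term is absorbed by the left side. Since $\beta>\alpha$, a further restriction of $T$ and $N_*$ gives $r_{N_*}\le\mathsf r\le\eta N_*^{-1-\alpha}$. This proves Proposition \ref{p2}, and with it Theorems \ref{main} and \ref{main2}. \qed

\end{document}
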